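# Fault-Tolerant Labeling for Approximate Distances in Directed Planar Graphs with Many Failures

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the vertices of a directed planar graph $G$ with edge lengths in $\{1,\dots,W\}$ can be given labels of $\mathrm{poly}(k,1/\varepsilon,\log(nW))$ bits with the following property. The labels of $s$, $t$ and any set $F$ of at most $k$ failed vertices determine a $(1+\varepsilon)$-approximation of the $s$-to-$t$ distance in $G\setminus F$. The degree of the polynomial is an absolute constant, and the query time obeys the same bound. Polylogarithmic labels were previously known for one failure [BCG+25]. To our knowledge, two failures were open even for reachability.

## 1 Introduction

A fault-tolerant distance labeling distributes a description of a network among its vertices. A query presents the labels of a source, a destination and the vertices that have failed. From these labels alone it must estimate the distance in what remains of the network. We study this problem in directed planar graphs, and begin with the related work.

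**Exact distances.** Exact labels for weighted planar graphs need $\Omega(\sqrt n)$ bits even without failures [GPPR04]. With one failure, $\tilde O(n^{2/3})$ bits suffice [BCG+22]. The exact oracles of [CMT19] allow several failures, with polynomial tradeoffs between space and query time. Short labels therefore require approximation.

**Approximate distances in undirected graphs.** Abraham, Chechik and Gavoille [ACG12] gave polylogarithmic $(1+\varepsilon)$-approximate labels for undirected planar graphs under any number of failures. For general undirected graphs, recent schemes give constant approximation under many edge failures [HLRS26] or vertex failures [Lon26].

**Reachability and approximate distances in directed planar graphs.** Thorup [Tho04] obtained polylogarithmic labels for both problems in the absence of failures. Italiano, Karczmarz and Parotsidis [IKP21] gave a near-optimal centralized reachability oracle for one failure. Boneh, Chechik, Golan, Mozes and Weimann [BCG+25] gave polylogarithmic labels for reachability and $(1+\varepsilon)$-approximate distances, again for one failure.

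**Remaining research questions.** Boneh et al. suggest that their result should extend to multiple failures. There are two questions here. The first is whether short labels exist for two failures, or for any constant number. The second is the dependence on the number $k$ of failures. Storing replacement paths, then replacements for those, and so on, leads to bounds exponential in $k$. Such bounds are useless once $k$ exceeds $\log n$.

**Our results.** We give labels whose size is polynomial in $k$.

**Theorem 1.1.** *Let $G$ be an $n$-vertex directed planar graph with edge lengths in $\{1,\dots,W\}$, let $1\le k\le n$, and let $0<\varepsilon\le1$. The vertices of $G$ have labels of $\mathrm{poly}(k,1/\varepsilon,\log(nW))$ bits such that, from the labels of $s$, $t$ and the vertices of any set $F$ with $|F|\le k$, one can compute a value between $\mathrm{dist}_{G\setminus F}(s,t)$ and $(1+\varepsilon)\,\mathrm{dist}_{G\setminus F}(s,t)$. The query time is $\mathrm{poly}(k,1/\varepsilon,\log(nW))$.*

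Thus the labels are polylogarithmic for polylogarithmically many failures. For every $\eta>0$ there is a $c>0$ such that they have $O(n^\eta)$ bits under $n^c$ failures, when $\varepsilon$ is fixed and $W$ is polynomial in $n$. Reachability is a special case. Edge failures are covered by doubling all lengths and subdividing every edge.

The degree of the polynomial is large, and we have not optimized it. The construction ranges over all failure sets, so we claim no efficient preprocessing. We do not know whether the dependence on $k$ can be removed, as it is for undirected graphs.

## 2 Technical Overview

### 2.1 Challenges in extending [BCG+25]

The scheme of [BCG+25] follows a path from $s$ to a directed separator path $P$, and looks for the first vertex of $P$ that can be reached within a given budget. We keep this approach. Two obstacles arise when there are many failures.

First, the failures can break $P$ into many parts, and a shortest path may visit all of them. Second, the first reachable vertex depends on all the failures together. There are $n^{\Theta(k)}$ failure sets, and no single label can record the answers for the sets that contain its vertex.

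### 2.2 High level overview of our labels

**Separators without failures.** We remove the first obstacle by changing the separators. For any distribution on failure sets, we find separators that consist of single vertices and of paths that rarely contain a failure. A failed single vertex is harmless, since no surviving path uses it. Consequently, among $O(k\log n)$ decompositions there is one for each failure set in which no longer separator path fails.

**One vertex suffices to name the landing point.** Our main lemma removes the second obstacle. It assigns to each vertex a short list of vertices of $P$, and it defines subgraphs, called regions, with small overlap. A path to $P$ that avoids $F$ can then be replaced by an almost equally short one of one of two kinds. Either it lies in a region that contains no failure, or its last vertex is in the list of a *single* failure.

To see why, consider two such paths, for different failure sets, that end at different vertices of $P$. Suppose they meet at a vertex from which their remaining lengths are nearly equal. The path with the later endpoint would gain by switching to the other. So, if it is optimal, one of its failures lies on the other path. That failure should store the later endpoint.

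We pair up the paths of all queries by a stable matching, which keeps the overlap of the paired suffixes small. We then use planarity to show that most of the matching runs between few pairs of endpoints. This step takes the place of the "good cross–bad cross" arguments of [BCG+25].

**Halving the length.** A directed path can cross $P$ many times, so cutting it at all crossings is too expensive. We cut only at the last visit to $P$ before its midpoint and at the first visit after it. The two outer parts are shorter by a constant factor, and are handled at a smaller distance scale. The middle part avoids $P$, and moves down the decomposition. Every endpoint created by this recursion comes from the list of a failure, so the depth of the recursion does not multiply the label size.

**Tools from earlier work.** The layering in Section 5 is Thorup's [Tho04]. Stable matchings have been used to combine path systems in proofs of Pym's linkage theorem; see [Fle03]. We also use isolation by sampling [VV86], the sampling method of Clarkson and Shor [CS89], and the crossing lemma [ACNS82]. The alternation bound in Section 6.4 is the familiar consequence of planarity used in [LP19].

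## 3 Preliminaries

We assume that $G$ has no loops or parallel edges, and fix a plane embedding. Antiparallel edges are allowed. Paths are directed and simple unless stated otherwise, and walks may repeat vertices. Auxiliary graphs may have edges of length zero. A walk is *$F$-free* if it has no vertex in $F$. For vertices of a path $P$, we write $p\le p'$ if $p$ is not after $p'$, and $P[p,p']$ for the subpath between them.

**Cutting along a path.** Prolong the drawing of $P$ slightly at both ends into incident faces. Every end of another edge that lies on $P$ is now on the left or on the right. *Cutting along $P$* replaces $P$ by two copies that bound an empty disc, called the *slit*. Each edge end is attached to the copy on its side. The Jordan curve theorem gives the following.

**Fact 3.1.** *Let $p_1<p_2<p_3<p_4$ lie on one copy of $P$. In the cut graph, a weakly connected subgraph containing $p_1,p_3$ shares a vertex with every weakly connected subgraph containing $p_2,p_4$.*

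Two pairs of elements of a linear order *interleave* if they are $\{p_1,p_3\}$ and $\{p_2,p_4\}$ with $p_1<p_2<p_3<p_4$.

**Fact 3.2.** *Consider a simple graph with $m$ linearly ordered vertices and $e$ edges. If no two edges interleave, then $e\le2m$. If $e\ge4m$, then at least $e^3/(32m^2)$ pairs of edges interleave.*

*Proof.* In the first case the graph is outerplanar. In the second, let $X$ be the number of interleaving pairs, and keep each vertex with probability $q=4m/e$. The first statement gives $q^2e\le2qm+q^4X$. ∎

We use two published theorems.

**Theorem 3.3** (Lipton and Tarjan [LT79]). *Every $m$-vertex planar graph with nonnegative vertex weights has $O(\sqrt m)$ vertices whose removal leaves components of at most $2/3$ of the total weight each.*

**Theorem 3.4** (Aharoni and Fleiner [AF03]). *Suppose each vertex $j$ of a finite hypergraph has a linear preference order on the edges containing it. Then there are weights $x(e)\ge0$ such that:*

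1. *the edges containing any one vertex have total weight at most $1$;*
2. *every edge $e$ contains a vertex $j$ such that the edges $j$ likes at least as much as $e$ have total weight $1$.*

Such weights are a *fractional stable matching*. Parallel edges are allowed, since one can add a private vertex to each edge.

## 4 Approximate Distance Labeling

### 4.1 Reduction into two simpler problems

An *$r$-hierarchy* is a rooted tree whose nodes are pairs $(H,P)$. Here $H$ is a subgraph of $G$, and $P$ is a path in $H$ that is a shortest path of $G$ and has length at most $r$. The graphs of the children are vertex-disjoint subgraphs of $H\setminus P$. Every path of $H\setminus P$, including every single vertex, lies in one of them.

The *height* of a node is the largest number of nodes on a downward path from it. A hierarchy *avoids* $F$ if each of its paths with at least two vertices is $F$-free.

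**Lemma 4.1.** *For every $r$ there is a family of $r$-hierarchies of height at most $\Lambda=O(k^4\log^6 n)$, with each vertex in $O(k\log n)$ of them, that has the following property. For every $F$ with $|F|\le k$ and every path $Q$ of length at most $r$, some hierarchy avoids $F$ and contains $Q$ in its root graph.*

Let $P$ be a path in a digraph $U$. A *landing system* consists of *regions* $(Z,c)$, with $Z\subseteq V(U)$ and $c\in P$, and a *list* of vertices of $P$ for each vertex of $U$. Its *load* is the maximum, over all vertices, of the length of the vertex's list plus the number of regions containing it.

**Lemma 4.2.** *Let $U$ be a plane digraph with $O(n)$ vertices, let $P$ be a path in $U$ of length at most $\rho$, and let $0<\Delta\le\rho$. Put $U^*=U$. If no edge outside $P$ has its tail on $P$, one may instead put $U^*=U-E(P)$.*

*There is a landing system of load $\mathrm{poly}(k,\rho/\Delta,\log n)$ with the following property. Suppose $|F|\le k$, $F\cap P=\emptyset$, $y\in P$, and $\mathrm{dist}_{U^*\setminus F}(a,y)\le\rho$. Then there is $c\le y$ with*

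$$\mathrm{dist}_{U^*\setminus F}(a,c)+\mathrm{len}(P[c,y])\le\mathrm{dist}_{U^*\setminus F}(a,y)+\Delta$$

*such that one of the following holds:*

1. *$c$ is in the list of a vertex of $F$;*
2. *some region $(Z,c)$ is disjoint from $F$ and contains a shortest $a$-to-$c$ path of $U^*\setminus F$.*

We prove these lemmas in Sections 5 and 6. We first derive the theorem from them.

### 4.2 Proof of Theorem 1.1

Let $r_i=\frac12(\frac32)^i$ for $0\le i\le I$, where $I=O(\log(nW))$ and $r_I\ge nW$. Put $\varepsilon'=\varepsilon/(2I)$. For each scale $r=r_i$ with $i\ge1$, take the hierarchies of Lemma 4.1, and set

$$\rho=2r,\qquad \Delta=\frac{\varepsilon' r}{40\Lambda}.$$

At every node $(H,P)$ we apply Lemma 4.2 to three kinds of instances.

**The plain instance.** Take $U^*=U=H$ and the path $P$.

**The entry instance for a side $\sigma$.** Cut $H$ along $P$ and delete both copies of $P$. For each edge $(u,y)$ with $u\notin P$ that enters $y\in P$ from side $\sigma$, create a new vertex, a *port*, at the place where the edge meets the slit. The edge now ends at this port, and we say that the port *represents* $y$.

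Join the ports, in their order along $P$, by a new path $P^*$ drawn inside the slit. The length of an edge of $P^*$ is the distance along $P$ between the vertices that its ends represent. Apply the lemma to $P^*$, with $U^*=U-E(P^*)$.

**The hop instance for a side $\sigma$ and a level $d\le\log_2 n$.** Number the vertices of $P$ consecutively from $0$. Divide them into dyadic intervals of size $2^{d+1}$, each with an *early half* and a *late half*. The last interval may be incomplete.

Cut along $P$ and keep $H\setminus P$. Also keep both copies of every late half, with the edges of $P$ inside it and the edges from it to $H\setminus P$. Create a port for every edge outside $P$ that enters an early half from side $\sigma$ and has its tail in $H\setminus P$ or in a late half. Delete everything else, and add $P^*$ as before.

In this instance, a path of $U^*$ that starts in a late half follows that half, leaves it, and does not meet $P$ again before its port.

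We also form the plain and entry instances for the reversals of $H$ and $P$.

**The labeling.** The *record* of a vertex $v$ contains its name and the following items.

1. For each hierarchy containing $v$, the identifier of the path $P$ on which $v$ lies, and the length of the prefix of $P$ ending at $v$.
2. For each region $(Z,c)$ that contains $v$ or a copy of $v$, the identifier of the region, the vertex $y$ that $c$ is or represents, and the distance in $U^*[Z]$ from $v$, or its copy, to $c$. Ports do not count as copies. We say that $v$ *points to* $y$.
3. For each dyadic interval containing $v$ on a path of item 1, the first vertex of its late half, if there is one. Again $v$ points to that vertex.

Let $\mathrm{List}(v)$ be the union of the lists of $v$ in all instances, with each port replaced by both ends of its edge in $G$. The *label* of $v$ stores these edges with their lengths. It also stores the records of all vertices that can be reached from $\{v\}\cup\mathrm{List}(v)$ by following at most three pointers.

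**Size.** A vertex occurs in $O(Ik\Lambda\log n)$ nodes, and each node has $O(\log n)$ instances. All loads are polynomial in $k$, $1/\varepsilon$ and $\log(nW)$. Hence so are the sizes of the records, lists and labels.

**Decoding.** If $s$ or $t$ has failed, return $\infty$. Otherwise, call a vertex *known* if it is not in $F$ and its record occurs in one of the given labels. Form a graph on the known vertices with three kinds of arcs:

- the stored edges;
- an arc from $p$ to $p'$ of length $\mathrm{len}(P[p,p'])$, whenever $p\le p'$ lie on a hierarchy path $P$ that contains no failure;
- an arc from $v$ to $y$ with the length stored in item 2, whenever no failure's record mentions that region. For a reversed instance the arc goes from $y$ to $v$.

Let $\hat d$ denote distance in this graph. Return $\hat d(s,t)$, computed by Dijkstra's algorithm. The running time is polynomial in the total size of the labels.

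**Correctness.** Every arc stands for an $F$-free walk of the same length. Thus $\hat d(s,t)\ge\mathrm{dist}_{G\setminus F}(s,t)$.

For the other direction, call $s$, $t$ and the non-failed vertices of $\bigcup_{g\in F}\mathrm{List}(g)$ *members*. We prove the following claim by induction on $i$. It implies the theorem because $(1+\varepsilon')^I\le1+\varepsilon$.

**Claim 4.3.** *If $a,b$ are members and $\mathrm{dist}_{G\setminus F}(a,b)\le r_i$, then $\hat d(a,b)\le(1+\varepsilon')^i\,\mathrm{dist}_{G\setminus F}(a,b)$.*

For $i=0$ we have $a=b$. Let $i\ge1$, and write $r=r_i$ and $\gamma=(1+\varepsilon')^{i-1}$. By induction we may assume that the distance exceeds $r_{i-1}=2r/3$. Fix an $r$-hierarchy that avoids $F$ and contains a shortest $F$-free $a$-to-$b$ path in its root graph. Since $4\Lambda\Delta=\varepsilon' r/10$, it suffices to apply the next claim at the root.

**Claim 4.4.** *Let $(H,P)$ be a node of this hierarchy of height at most $h$. Let members $a,b$ be joined by an $F$-free path $Q$ in $H$ of length $\ell$, where $\ell+4h\Delta\le1.1r$. Then $\hat d(a,b)\le\gamma(\ell+4h\Delta)$.*

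*Proof.* Use induction on $h$, and assume $a\ne b$. If $Q$ misses $P$, it lies in a child and we are done. Otherwise $P$ is $F$-free: either it is a single vertex of $Q$, or this follows from the choice of the hierarchy. So all arcs along $P$ between known vertices are present.

We first establish the following statement.

> **(E)** Let $u\notin P$ be a member and let $z\in P$ be known. Suppose an $F$-free $u$-to-$z$ path of length $\ell'\le\ell+3\Delta$ stays in $H\setminus P$ until it enters $P$, and then follows $P$. Then $\hat d(u,z)\le\gamma(\ell'+\Delta+4(h-1)\Delta)$.

Apply Lemma 4.2 to $u$ and the port of this path, in the appropriate entry instance. We obtain an edge $(u',y')$ with $y'\le z$, and an $F$-free path from $u$ to $u'$ in $H\setminus P$. Together with $P[y',z]$, these have length at most $\ell'+\Delta$.

In outcome 2, there is a region arc from $u$ to $y'$. In outcome 1, both $u'$ and $y'$ are members and their edge is stored, and we apply induction on $h$ to the path from $u$ to $u'$. Either way (E) follows. The statement with all directions reversed holds by symmetry.

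*The outer parts.* Call a visit of $Q$ to $P$ *early* if it occurs within length $\ell/2$ of $a$ along $Q$, and *late* otherwise.

Suppose there is an early visit, and let $y$ be the last one. The plain instance gives $c\le y$ and an $F$-free $a$-to-$c$ path of length $\ell_1$ with

$$\ell_1+\mathrm{len}(P[c,y])\le\mathrm{len}(Q[a,y])+\Delta.$$

In outcome 2, $a$ points to $c$ and a region arc gives $\hat d(a,c)\le\ell_1$. In outcome 1, $c$ is a member. Since $\ell_1\le0.55r+\Delta\le r_{i-1}$, Claim 4.3 for $i-1$ applies. In both cases $\hat d(a,c)\le\gamma\ell_1$. If there is no early visit, put $c=a$ and $\ell_1=0$.

Symmetrically, the first late visit $y'$ gives $c'\ge y'$ and a length $\ell_2$ with $\hat d(c',b)\le\gamma\ell_2$. If there is no late visit, put $c'=b$ and $\ell_2=0$.

Let $R$ be the $c$-to-$c'$ walk $P[c,y]\cdot Q[y,y']\cdot P[y',c']$. If there is no early visit, it starts at $a$ along $Q$. If there is no late visit, it ends at $b$ along $Q$. We have $\ell_1+\mathrm{len}(R)+\ell_2\le\ell+2\Delta$. So it remains to show

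$$\hat d(c,c')\le\gamma\bigl(\mathrm{len}(R)+2\Delta+4(h-1)\Delta\bigr).\tag{1}$$

*The middle part.* If only one kind of visit occurs, (1) follows from (E) or its reversal. If both occur and $c\le c'$, use the arc along $P$, which is a shortest path of $G$.

In the remaining case $y'\le c'<c\le y$. Take the smallest dyadic interval containing $y'$ and $y$. It contains $c$, its early half contains $y'$, and its late half contains $y$. Let $z$ be the later of $c$ and the first vertex of the late half. Then $z$ is within two pointers of a member.

The path $P[z,y]\cdot Q[y,y']$ lies in a hop instance, and starts at one of the two copies of $z$. Apply Lemma 4.2 there. We obtain an edge $(u,y'')$ with $y''\le y'$, and an $F$-free path from $z$ that ends with this edge. Together with $P[c,z]$ and $P[y'',c']$, it has length at most $\mathrm{len}(R)+\Delta$.

In outcome 2, $y''$ is within three pointers of a member, and a region arc joins $z$ to $y''$.

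In outcome 1, $u$ and $y''$ are members and their edge is stored. If $u\in P$, the path from $z$ to $u$ follows $P$ and is an arc. Otherwise it follows $P$ and then stays in $H\setminus P$, so the reversal of (E) applies.

Each case gives (1). ∎

This completes the proof of Theorem 1.1.

## 5 The Hierarchies (Proof of Lemma 4.1)

### 5.1 Light separators

In this subsection graphs are undirected. A path in a rooted tree is *vertical* if one of its ends is an ancestor of the other.

**Lemma 5.1.** *Let a connected plane graph have a rooted spanning tree $T$ and nonnegative vertex weights of total $1$. Let $K\ge6$. There are $O(K)$ marked vertices and $O(K)$ vertical paths such that:*

1. *the unmarked vertices on these paths have total weight $O(1/\sqrt K)$;*
2. *after the paths and the marked vertices are removed, every component has weight at most $2/3$.*

*Proof.* If there are fewer than three vertices, mark them all. Otherwise, mark the root and all vertices of weight above $1/K$, and set their weights to zero. Triangulate the graph.

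Each non-root vertex gives its weight to both triangles incident to its parent edge. A triangle receives at most $2/K$, and the total received is at most $2$.

The duals of the non-tree edges form a spanning tree on the triangles, of maximum degree three. Root it at a leaf. Going upward, detach a subtree whenever its remaining weight reaches $1/K$. This divides the triangles into at most $2K+1$ connected *parts*, each of weight at most $4/K$.

The graph in which two parts are adjacent if they share an edge is planar. Assign the weight of each vertex to one part incident to its parent edge, and apply Theorem 3.3. We obtain a set $\mathcal S$ of $O(\sqrt K)$ parts.

The *boundary* of a part consists of the edges with exactly one incident triangle in that part. All degrees in the boundary are even. If it has $j$ non-tree edges, its tree edges therefore form a forest with at most $2j$ vertices of odd degree. This forest splits into at most $j$ paths, and hence into at most $2j$ vertical paths. The sum of $j$ over all parts is $O(K)$.

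Choose these vertical paths for the parts in $\mathcal S$. Mark their top vertices, and mark the ends of the non-tree boundary edges of these parts. Every unmarked vertex on a chosen path has its parent edge on the boundary of a part in $\mathcal S$. Such vertices weigh at most $4|\mathcal S|/K$ in total, which proves item 1.

A remaining vertex lies on no boundary of a part in $\mathcal S$. Hence its incident triangles all lie in one part of $\mathcal S$, or all lie in one component of the graph of parts minus $\mathcal S$. Adjacent vertices share a triangle. Each remaining component thus weighs at most $\max(4/K,2/3)=2/3$. ∎

### 5.2 Layers and recursion

Delete the edges longer than $r$, and treat each weak component separately.

**Layers.** Following [Tho04], let $L_0$ be a single vertex. For odd $i$, let $L_i$ consist of the new vertices at distance at most $r$ from the union of the earlier layers. For even $i>0$, use distance to that union. Every vertex lies in some layer.

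The shortest path forests that define the layers together form a spanning tree $T$. Layer indices do not increase toward its root. A vertical path inside one layer is a shortest directed path, in one direction or the other, of length at most $r$.

A *band* is the subgraph induced by three consecutive layers. Each vertex is in at most three bands, and a vertical path meets a band in at most three such directed paths.

Every path $Q$ of length at most $r$ lies in a band. Indeed, let $v$ be a vertex of $Q$ in its lowest layer $L_i$. Every vertex of $Q$ is within distance $r$ from $v$ or to $v$, so its layer is at most $i+2$.

**One collection of hierarchies.** Let $\mathcal F$ be a nonempty family of sets of at most $k$ vertices. Give $v$ the weight

$$w(v)=\frac1n+\frac{|\{F\in\mathcal F:v\in F\}|}{|\mathcal F|}.$$

The total weight is at most $k+1$.

Each weak component of a band is the root graph of a hierarchy, built in rounds. For a current component $C$, apply Lemma 5.1 to the underlying graph of $T$'s component, with the normalized weights of $C$ and weight zero elsewhere. Remove the marked vertices of $C$ one at a time, as single-vertex paths. Then remove, one at a time, the remaining directed portions of the chosen vertical paths in $C$. Each removal is a node of the hierarchy. Finally, recurse on the resulting components. There are $O(\log n)$ rounds, since weights fall by a constant factor in each.

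To bound the height, note that $C$ is a component of the band minus all paths and marked vertices chosen at its ancestors. Including those of the current round, there are $O(K\log n)$ of them. Each meets a given vertical path in an interval. So each new vertical path contributes $O(K\log n)$ directed portions. The height is therefore $O(K^2\log^2 n)$.

The components of a band that are processed in one round are disjoint. By item 1 of Lemma 5.1, the vertices on paths with at least two vertices have total weight $O(k\log n/\sqrt K)$, summed over all bands and rounds. Choose $K=\Theta(k^2\log^2 n)$ so that this is at most $1/2$. Then at least half of the sets in $\mathcal F$ are avoided by all these hierarchies.

**All failure sets.** Start with all sets of at most $k$ vertices, and repeat the construction for the sets not yet avoided. After $O(k\log n)$ repetitions none remains. This proves Lemma 4.1. ∎

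## 6 The Landing Systems (Proof of Lemma 4.2)

For $p\in P$, let $\omega(p)$ be the length of the suffix of $P$ starting at $p$. The *cost* of a walk ending at $c\in P$ is its length plus $\omega(c)$. Extending a walk along $P$ does not change its cost.

A *route* is a pair $(Q,F)$. Here $Q$ is a path ending at a vertex of $P$, called its *target*, and $F$ is a set of at most $k$ vertices disjoint from $Q$ and $P$.

A family of routes is *$\delta$-rigid* if the following holds for each of its routes $(Q,F)$. Every $F$-free walk from the first vertex of $Q$ to an earlier target of the family costs more than $\mathrm{cost}(Q)+\delta$. Subfamilies of a rigid family are rigid.

A landing system *serves* a route $(Q,F)$ with target $c$ if $c$ is in the list of a vertex of $F$, or if some region $(Z,c)$ contains $Q$ and is disjoint from $F$.

**Lemma 6.1.** *Consider a $\delta$-rigid family of at most $N$ routes in a plane digraph, where $N\ge2$. Suppose their costs and the length of $P$ are at most $L\delta$, where $L\ge1$. Some landing system of load $\mathrm{poly}(k,L,\log N)$ serves all of them.*

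### 6.1 Reduction to rigid families

We derive Lemma 4.2 from Lemma 6.1. Let $P$ have $m$ vertices, and put $J=\lceil\log_2(m+1)\rceil$ and $\delta=\Delta/J$.

Call a triple $(a,F,y)$ as in Lemma 4.2 a *request*. Let $\alpha$ be the least cost of an $a$-to-$y$ path in $U^*\setminus F$. Let $O_j$ be the set of vertices $c\le y$ of $P$ that $a$ reaches in $U^*\setminus F$ at cost at most $\alpha+j\delta$. Since $1\le|O_0|\le|O_J|<2^J$, there is a $j<J$ with $|O_{j+1}|\le2|O_j|$. Fix such a $j$.

A set $S\subseteq V(P)$ *isolates* the request if $S\cap O_{j+1}$ is a single vertex and that vertex belongs to $O_j$. Put each vertex in $S$ independently with probability $q$, a power of two with $1/8<q|O_j|\le1/4$. The request is isolated with probability at least

$$q|O_j|\,(1-q|O_{j+1}|)\ge\frac1{16}.$$

There are $n^{O(k)}$ requests and $O(\log n)$ values of $q$. Hence there are $O(k\log^2 n)$ sets $S$ such that every request is isolated by one of them.

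Fix one of these sets. For each request that it isolates, let $c$ be the isolated vertex, and take a shortest $a$-to-$c$ path $Q$ in $U^*\setminus F$. Its cost is at most $\alpha+j\delta\le\alpha+\Delta$, which is the inequality in Lemma 4.2.

The resulting routes $(Q,F)$ are $\delta$-rigid in the graph formed by their paths and $P$. If $U^*=U$, a violating walk would give a second vertex of $S\cap O_{j+1}$. If $U^*=U-E(P)$, a violating walk must enter $P$ at a target of the family and then follow $P$. Its prefix up to that entry has the same cost, and again gives a second vertex of $S\cap O_{j+1}$.

Apply Lemma 6.1 with $L=\lceil3\rho/\delta\rceil$ for every $S$, and take the union of the landing systems. This proves Lemma 4.2. ∎

### 6.2 Matching the routes (Proof of Lemma 6.1)

We construct a landing system of polynomial load that serves an $\Omega(1/\log N)$ fraction of any nonempty rigid family. Repeating this $O(\log^2N)$ times proves the lemma.

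Group the targets by the number of routes ending at them. We can select $m$ targets, each with between $w$ and $2w$ routes, that account for an $\Omega(1/\log N)$ fraction of all routes. Consider only these routes, and let $M\ge mw$ be their number.

For a vertex $v$ on a route, let $\mathrm{rem}(v)$ be the cost of its suffix from $v$. Rigidity implies:

> **(R)** Every walk from $v$ to an earlier target, of cost at most $\mathrm{rem}(v)+\delta$, contains a failure of the route.

The *state* of the route at $v$ consists of $\lfloor\mathrm{rem}(v)/\delta\rfloor$ and the side from which the route next enters $P$. For $v\in P$, the side is left by convention. There are at most $4L$ states.

**The matching.** Form a hypergraph whose vertices are the routes. Each route has a singleton edge. Two routes with different targets have an edge *at $v$* for each common vertex $v$ at which their states agree.

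A route prefers edges at vertices closer to its target. It breaks ties arbitrarily, and ranks its singleton edge last. Let $x$ be a fractional stable matching, given by Theorem 3.4. Stability of the singleton edges shows that the edges at each route have total weight exactly $1$.

A route is *free* if its singleton edge has positive weight. All vertices of a free route are called *inner*. For any other route, take its first vertex at which it has an edge of positive weight. The inner vertices are those strictly after this vertex. Let $Z_c$ be the set of all inner vertices of routes with target $c$.

If $v$ is inner for a route, that route has positive weight on an edge that it ranks below all its edges at $v$. By stability, no edge is at a vertex that is inner for both of its routes. Two routes with different targets and a common inner vertex therefore have different states there. Consequently,

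$$\text{each vertex belongs to at most }4L\text{ of the sets }Z_c.\tag{2}$$

Consider an edge of positive weight at $v$, between routes with targets $c<c'$. By (R), the suffix of the first route from $v$ contains a failure of the second. This failure is not $v$, since $v$ lies on both routes. So it is inner for the first route, and

$$\text{the route with target }c'\text{ has a failure in }Z_c.\tag{3}$$

For two targets, let $x(c,c')$ be the total weight of the edges between their routes. For every $c$ we have $\sum_{c'}x(c,c')\le2w$. Call the pair *heavy* if $x(c,c')\ge w/D_0$, and *light* otherwise. The parameter $D_0$ is a power of two given by the next claim.

**Claim 6.2.** *For some $D_0=\mathrm{poly}(k,L,\log N)$, the light pairs have total weight at most $mw/8$.*

**The regions and lists.** Make every $(Z_c,c)$ a region. Put $c$ in the list of every vertex of $Z_c$. For each heavy pair $c<c'$, also put $c'$ in the list of every vertex of $Z_c$. A target is in at most $2D_0$ heavy pairs, so by (2) the load is $O(LD_0)$.

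Every free route is served. Its path lies in $Z_c$, and either $Z_c$ avoids its failures or one of those failures lists $c$. If at least $M/2$ routes are free, we are done.

Otherwise, the non-singleton edges have total weight at least $M/4$. By Claim 6.2, the heavy pairs carry at least $M/8$. By (3), each positive edge of a heavy pair serves its route with the later target. Each route has total weight $1$, so at least $M/8$ routes are served. ∎

### 6.3 Bounding the light pairs (Proof of Claim 6.2)

We need the following geometric lemma, proved in Section 6.4.

**Lemma 6.3.** *Let $U'$ be a weakly connected plane digraph containing $P$, in which all other edges attach to $P$ from the same side. Put $\varphi_v(p)=\mathrm{dist}_{U'}(v,p)+\omega(p)$.*

*Let $\mathcal I$ be a multiset of subpaths of $P$, each with at least one edge, such that every edge lies in at most two of them. Given $\beta,\eta>0$, call $P[p,p']$ steep for $v$ if*

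$$\varphi_v(p')\le\beta\qquad\text{and}\qquad\varphi_v(p)>\varphi_v(p')+\eta.$$

*Then only $O((1+\beta/\eta)|\mathcal I|)$ pairs from $\mathcal I$ are steep for a common vertex.*

Suppose the light pairs weigh more than $mw/8$. Pairs of weight below $w/(8m)$ contribute less than $mw/16$. Put $\lambda=\log_2(16m)$. For some power of two $D>D_0$, the pairs with weight in $[w/D,2w/D)$ thus carry at least $mw/(16\lambda)$. They form a graph $\Gamma$ on the targets, with maximum degree at most $2D$ and at least $Dm/(32\lambda)$ edges.

We show that $D\le\mathrm{poly}(k,L,\lambda)$. This is a contradiction when $D_0$ is a large enough polynomial.

**Legs.** For every edge of $\Gamma$, choose one corresponding edge of positive weight in the matching. Take the suffixes of its two routes from the vertex at which that edge lies, and call them its *legs*. A leg $B$ inherits a target $c(B)$, a failure set $F_B$, and the function $\mathrm{rem}_B$. There are at most $2D$ legs per target and at most $2Dm$ in total.

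A leg $A$ *obstructs* $B$ if a vertex of $A$ other than its first belongs to $F_B$. That vertex is in $Z_{c(A)}$. By (2), the legs that obstruct $B$ have at most $\kappa=4kL$ different targets.

Let $p(B)$ be the first vertex of $B$ on $P$. The prefix of $B$ ending there is its *hop*. Define

$$\mathrm{res}(B)=\mathrm{rem}_B(p(B))-\omega(p(B)),$$

and call $\lfloor2\,\mathrm{res}(B)/\delta\rfloor$ the *grade* of $B$. There are $O(L)$ grades. We will use the following observation.

> **(O)** If $A$ and $B$ have the same grade, $c(A)<c(B)$, and $p(B)\le p(A)$, then $A$ obstructs $B$.

Indeed, go from $p(B)$ along $P$ to $p(A)$, and then follow $A$. This walk costs

$$\omega(p(B))+\mathrm{res}(A)<\mathrm{rem}_B(p(B))+\delta/2.$$

By (R) it meets $F_B$. Since $F_B$ misses $P$, it does so on $A$ after $p(A)$.

The two legs of an edge of $\Gamma$ enter $P$ from the same side, because their states agree. Keep only the edges with the most frequent combination of side and two grades, and only the legs of those edges. There remain $\Omega(Dm/(\lambda L^2))$ edges.

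Let $X$ be the number of pairs of remaining legs whose hops share a vertex outside $P$. We bound $X$ from both directions.

**A lower bound.** For each of the at most two grades and each target, mark the last vertex $p(B)$ among legs with that grade and target. Cutting $P$ after the marked vertices gives at most $2m+1$ *blocks*.

Within one block, the legs of one grade have at most $\kappa+1$ targets. To see this, take such a leg $B$ with the latest target. Any other target that occurs in the block with this grade has a leg $A$ whose vertex $p(A)$ is marked. This vertex is at or after the end of the block. By (O), $A$ obstructs $B$, and there are at most $\kappa$ such targets.

Map each remaining edge of $\Gamma$ to the blocks in which its two hops end. At most $(2\kappa+2)^2$ edges have the same image. If $D$ exceeds a suitable polynomial in $k,L,\lambda$, we thus obtain

$$\Omega\!\left(\frac{Dm}{\lambda L^2\kappa^2}\right)$$

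different pairs of distinct blocks, and this number is at least $4(2m+1)$. Choose one edge of $\Gamma$ for each such pair.

The two hops of an edge form a weakly connected subgraph. If the block pairs of two chosen edges interleave, Fact 3.1 shows that their subgraphs share a vertex. Their four ends on $P$ are distinct, so this vertex lies outside $P$. Fact 3.2 now gives

$$X=\Omega\!\left(\frac{D^3m}{\lambda^3L^6\kappa^6}\right).\tag{4}$$

**An upper bound.** There are $O(\kappa D^2m)$ pairs of legs that have the same target or in which one obstructs the other. Let $X'$ count the other pairs contributing to $X$.

Sample each leg independently with probability $q=1/(8D(\kappa+1))$. A sampled leg is *clean* if no other sampled leg obstructs it or has the same target. Both legs of a pair counted by $X'$ are clean with probability at least $q^2/2$.

By (O), the clean legs of one grade reach $P$ at distinct vertices, in the order of their targets. For each clean leg $B$ other than the first of its grade, let $B^-$ be its predecessor, and put

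$$I_B=P[p(B^-),p(B)].$$

Every edge of $P$ lies in at most two of these intervals. Let $U'$ consist of $P$ and the hops of all clean legs.

We claim that $I_B$ is steep for every vertex $v$ on the hop of $B$, with $\beta=2L\delta$ and $\eta=\delta/2$. First, following the hop gives

$$\varphi_v(p(B))\le\mathrm{rem}_B(v)-\mathrm{res}(B)\le2L\delta.$$

Next, take any path in $U'$ from $v$ to $p(B^-)$, and continue along $B^-$. Each vertex after $v$ lies on $P$ or is a non-first vertex of a clean leg. Since $B$ is clean, the walk is $F_B$-free. It ends at an earlier target, so (R) gives

$$\varphi_v(p(B^-))+\mathrm{res}(B^-)>\mathrm{rem}_B(v)+\delta.$$

This inequality also holds if there is no such path. The two legs have the same grade, so $\varphi_v(p(B^-))>\varphi_v(p(B))+\delta/2$, as claimed.

By Lemma 6.3, the number of pairs of clean legs with intersecting hops is $O(L)$ times the number of clean legs. This includes the pairs that involve the first leg of a grade. Taking expectations gives $X'q^2/2=O(LqDm)$. Therefore

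$$X=O(\kappa LD^2m).\tag{5}$$

Comparing (4) and (5) yields $D=O(\lambda^3L^7\kappa^7)$. Since $m\le N$, the claim follows. ∎

### 6.4 Steep intervals (Proof of Lemma 6.3)

Add a reverse copy of each edge with length greater than $\beta+\eta$, drawing the copies of the edges of $P$ on the occupied side. All distances become finite, and steep intervals remain steep. Each function $\varphi_v$ is nonnegative and non-increasing along $P$.

**No four alternations.** For vertices $u,v$ and a real number $\theta$, the function $\varphi_u-\varphi_v-\theta$ cannot have strictly alternating signs at four vertices in order along $P$.

Suppose it is negative at $p_1,p_3$ and positive at $p_2,p_4$. By the triangle inequality, every vertex $z$ on shortest paths from $u$ to $p_1$ and $p_3$ satisfies

$$\mathrm{dist}(u,z)-\mathrm{dist}(v,z)<\theta.$$

Every vertex on shortest paths from $v$ to $p_2$ and $p_4$ satisfies the opposite strict inequality. These two subgraphs are disjoint, contrary to Fact 3.1. The other sign pattern is symmetric.

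**Sampling.** If two intervals share an edge, one contains the first edge of the other. There are at most $|\mathcal I|$ such pairs. It remains to count the edge-disjoint pairs that are steep for a common vertex. Fix such a vertex for each pair.

Call an interval *weakly steep* if it satisfies the definition with $2\beta$ in place of $\beta$. The multiset $\mathcal I$ splits into two families of edge-disjoint intervals. By monotonicity of $\varphi_v$, at most $b=2(2\beta/\eta+1)$ intervals are weakly steep for any one vertex.

Sample each interval with probability $q=1/(2(b+2))$. A pair *survives* if both its intervals are sampled, and no other sampled interval is weakly steep for its vertex or contains the first edge of either interval. Each pair survives with probability at least $q^2/2$. The intervals occurring in surviving pairs are pairwise edge-disjoint, and so are linearly ordered.

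We show below that surviving pairs do not interleave. By Fact 3.2, their expected number is then at most $2q|\mathcal I|$. Hence there are at most $4|\mathcal I|/q$ pairs, which proves the lemma.

**Surviving pairs do not interleave.** Suppose $I_1<I_2<I_3<I_4$, where $\{I_1,I_3\}$ survives with vertex $u$ and $\{I_2,I_4\}$ survives with vertex $v$. Put $\psi=\varphi_u-\varphi_v$.

From the end of $I_1$ onward we have $\varphi_u\le\beta$. Neither $I_2$ nor $I_4$ is weakly steep for $u$, so $\varphi_u$ falls by at most $\eta$ on each. Since $\varphi_v$ falls by more, $\psi$ is larger at the end of each of these intervals than at its start. Similarly, $\psi$ is smaller at the end of $I_3$ than at its start.

Let $z$ minimize $\psi$ between the start of $I_3$ and the end of $I_4$. Its value is strictly below the values at both of these endpoints. Also $\psi(z)\ge-\beta$, because $\varphi_v(z)\le\beta$.

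Suppose some $p$ before the start of $I_3$ has $\psi(p)\le\psi(z)$. Take $\theta$ slightly above $\psi(z)$. The signs of $\psi-\theta$ alternate at $p$, the start of $I_3$, $z$, and the end of $I_4$. This is impossible.

Thus $\psi>\psi(z)\ge-\beta$ at every vertex up to the start of $I_3$. In particular, $\varphi_v<2\beta$ at the end of $I_1$. Since $I_1$ is not weakly steep for $v$, the function $\psi$ is smaller at the end of $I_1$ than at its start.

Let $z'$ minimize $\psi$ between the start of $I_1$ and the end of $I_2$. Its value is strictly below the values at both endpoints, and is above $\psi(z)$. Take $\theta$ slightly above $\psi(z')$. The signs of $\psi-\theta$ alternate at the start of $I_1$, $z'$, the end of $I_2$, and $z$. This is again impossible. ∎

## References

- **[ACG12]** I. Abraham, S. Chechik, and C. Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. *STOC*, 1199–1218, 2012.
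- **[ACNS82]** M. Ajtai, V. Chvátal, M. Newborn, and E. Szemerédi. Crossing-free subgraphs. *Annals of Discrete Mathematics*, 12:9–12, 1982.
- **[AF03]** R. Aharoni and T. Fleiner. On a lemma of Scarf. *Journal of Combinatorial Theory, Series B*, 87(1):72–80, 2003.
- **[BCG+22]** A. Bar-Natan, P. Charalampopoulos, P. Gawrychowski, S. Mozes, and O. Weimann. Fault-tolerant distance labeling for planar graphs. *Theoretical Computer Science*, 918:48–59, 2022.
- **[BCG+25]** I. Boneh, S. Chechik, S. Golan, S. Mozes, and O. Weimann. Õptimal fault-tolerant labeling for reachability and approximate distances in directed planar graphs. arXiv:2503.18474, 2025.
- **[CMT19]** P. Charalampopoulos, S. Mozes, and B. Tebeka. Exact distance oracles for planar graphs with failing vertices. *SODA*, 2110–2123, 2019.
- **[CS89]** K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete & Computational Geometry*, 4:387–421, 1989.
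- **[Fle03]** T. Fleiner. A fixed-point approach to stable matchings and some applications. *Mathematics of Operations Research*, 28(1):103–126, 2003.
- **[GPPR04]** C. Gavoille, D. Peleg, S. Pérennes, and R. Raz. Distance labeling in graphs. *Journal of Algorithms*, 53(1):85–112, 2004.
- **[HLRS26]** B. Haeupler, Y. Long, A. Roeyskoe, and T. Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.
- **[IKP21]** G. F. Italiano, A. Karczmarz, and N. Parotsidis. Planar reachability under single vertex or edge failures. *SODA*, 2739–2758, 2021.
- **[Lon26]** Y. Long. Vertex-failure distance oracles and labeling schemes: Compact and constant-approximate. arXiv:2610.02016, 2026.
- **[LP19]** J. Li and M. Parter. Planar diameter via metric compression. *STOC*, 2019.
- **[LT79]** R. J. Lipton and R. E. Tarjan. A separator theorem for planar graphs. *SIAM Journal on Applied Mathematics*, 36(2):177–189, 1979.
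- **[Tho04]** M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *Journal of the ACM*, 51(6):993–1024, 2004.
- **[VV86]** L. G. Valiant and V. V. Vazirani. NP is as easy as detecting unique solutions. *Theoretical Computer Science*, 47:85–93, 1986.
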